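\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand\R{\mathbb{R}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\hol}{\operatorname{hol}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}
\title[Eigenfunctions on lattice polygons]{Almost optimal $L^6$ bounds for eigenfunctions on regular and other lattice polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $L^p$ norms of Laplace eigenfunctions on lattice (Veech) polygons, a class which contains all regular polygons and all polyominoes. We prove that every Dirichlet or Neumann eigenfunction with eigenvalue $\lambda^2\geq1$ satisfies $\|u\|_{L^6}\leq C_\epsilon\lambda^{\epsilon}\|u\|_{L^2}$ for each $\epsilon>0$. This is optimal up to $\epsilon$ and replaces the factor $\lambda^{1/6}$ of Blair, Ford and Marzuola. The main step is a pointwise bound for the waves which graze a periodic row of corners and are diffracted by all of them.
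\end{abstract}

\maketitle

\section{Introduction}

Consider the eigenvalue problem
\begin{equation}\label{eq:eig}
-\Delta u=\lambda^2u,\qquad \|u\|_{L^2}=1,\qquad \lambda\geq1,
\end{equation}
on a compact surface or a plane domain. On a smooth closed surface, Sogge \cite{So} proved that
\begin{equation}\label{eq:sogge}
\|u\|_{L^p}\leq C\lambda^{\delta(p)},\qquad \delta(p)=\max\Big\{\frac14-\frac1{2p},\ \frac12-\frac2p\Big\},\qquad 2\leq p\leq\infty,
\end{equation}
and the sphere shows that this is sharp. A basic problem is to find the true growth in a given geometry. On the square torus the $L^4$ norms are bounded (Zygmund \cite{Zy}), and on every flat two-dimensional torus the decoupling theorem of Bourgain and Demeter \cite{BD} gives $\|u\|_{L^6}=O(\lambda^\epsilon)$. Bounds of size $\lambda^\epsilon$ are conjectured for hyperbolic surfaces, see Sarnak \cite{Sa}. Such bounds are hard to prove when one has neither explicit eigenfunctions nor Hecke operators.

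Polygons are a natural test case, since they differ from tori only through diffraction at the corners. Blair, Ford and Marzuola \cite{BFM} proved \eqref{eq:sogge} for spectral clusters on every polygon, and pointed out that the exponent need not be optimal for individual eigenfunctions. For rational polygons, Marklof and Rudnick \cite{MR} showed that a density one sequence of eigenfunctions equidistributes in position; see also Hippi and Mikkelsen \cite{HM}. On the other hand, Bogomolny and Schmit \cite{BS} predicted that repeated diffraction confines some eigenfunctions to cylinders of periodic orbits, and Friedland and Uebersch\"ar \cite{FU} constructed scarred quasimodes. For $2<p\leq6$ we know of no published power improvement of \eqref{eq:sogge} on a polygon with a diffracting corner, such as the regular pentagon or the L-shaped membrane.

The purpose of this paper is to determine the exponent in this range for all lattice polygons. A \emph{translation surface} $X$ is a closed connected surface glued from plane polygons by translations. It is a \emph{lattice surface} if the derivatives of its orientation-preserving affine automorphisms form a lattice in $SL_2(\R)$. A polygon with angles in $\pi\Q$ unfolds by reflections to a translation surface, and it is a \emph{lattice polygon} if this is a lattice surface. Examples are the regular polygons and the right triangles with an angle $\pi/n$ (Veech \cite{V1,V2}), and the polyominoes, that is, polygons made of squares of a grid (Gutkin and Judge \cite{GJ}). On $X$ we use the Friedrichs Laplacian, with form domain $H^1(X)$.

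Our result reads as follows.

\begin{theorem}\label{thm:main}
Let $X$ be a lattice surface, or a lattice polygon with the Dirichlet or the Neumann condition. For every $\epsilon>0$ there is $C=C(X,\epsilon)$ such that every solution of \eqref{eq:eig} satisfies
\begin{equation}\label{eq:main}
\|u\|_{L^p(X)}\leq C\lambda^\epsilon,\qquad 2\leq p\leq6,
\end{equation}
and
\begin{equation}\label{eq:ball}
\int_{B(z,r)}|u|^2\leq C\lambda^\epsilon r^2,\qquad z\in X,\quad r\geq\lambda^{-1/3}.
\end{equation}
\end{theorem}

The bound \eqref{eq:main} is optimal up to $\epsilon$, because $\|u\|_{L^p}\geq c$. By H\"older's inequality it gives $\|u\|_{L^1}\geq c_\epsilon\lambda^{-\epsilon}$, and $\int_E|u|^2\leq C_\epsilon\lambda^\epsilon|E|^{2/3}$ for every measurable set $E$. Odd or even reflection turns an eigenfunction of a polygon into an eigenfunction of its unfolding, so we only have to treat surfaces.

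\begin{remark}
The theorem also holds for the Friedrichs Aharonov--Bohm operator on a polyomino with finitely many solenoids at rational points, when the fluxes are rational. Indeed, the magnetic holonomy on the unfolding is then finite. After a change of gauge, the eigenfunctions lift to a finite branched cover, which is tiled by squares and hence is a lattice surface.
\end{remark}

Diffraction also plays a role in the work of Miao, Yan and Zhang \cite{MYZ} on Bochner--Riesz means for one Aharonov--Bohm solenoid, which is close in method to \cite{BFM} and was carried over to flat cones in \cite{JZZ}. They separate the geometric wave, which obeys the Euclidean theory, from the diffracted wave. The latter is large only within the Fresnel angle of the shadow boundary, and its size accounts for the Euclidean critical exponent (see \cite[Section 5]{MYZ}). A similar division appears below, up to distances $\lambda^{1/3}$, where their kernel formula is no longer available. The main points of our proof are the following.

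\begin{itemize}
\item We cut the circle of directions into cells adapted to the periodic directions, and show that the part of $u$ in each cell is bounded pointwise by nearby $L^2$ mass. This replaces Jarn\'ik's bound \cite{Ja} for lattice points on short arcs.

\item A wave whose angle with a periodic direction exceeds the Fresnel angle is geometric: it can be moved into a cylinder, where the variables separate. For earlier uses of such cylinders see \cite{BZ,HHM}.

\item A wave within the Fresnel angle meets a whole row of cone points, as in \cite{BS}, and could form a boundary layer. An energy identity excludes this unless the layer is almost resonant. We treat that case with a rationality property of periods, derived from a theorem of M\"oller \cite{Mo}.

\item We sum the cells by decoupling in many small steps, a device of Pramanik and Seeger \cite{PS} (see also \cite{BHS}). Rectangles which contain a cone point are estimated by size alone, and this costs no power of $\lambda$ at $p=6$.
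\end{itemize}

Section \ref{sec:pre} contains the geometry and the decomposition of $u$ by directions. In Section \ref{sec:main} we deduce Theorem \ref{thm:main} from Propositions \ref{prop:G} and \ref{prop:D}, which are proved in Sections \ref{sec:G} and \ref{sec:D}. The appendix contains the proofs of two geometric lemmas.

\section{Cylinders and angular multipliers}\label{sec:pre}

Fix a small $\epsilon>0$. We may assume that $\lambda$ is large, and we put
\[
h=\lambda^{\epsilon^2},\qquad \eta=\lambda^{-1/3}.
\]
Implicit constants may depend on $X$ and $\epsilon$, but the exponent in $h^C$ is absolute. A quantity is \emph{negligible} if it is $O(\lambda^{-N})$ for every $N$. We write $O(\lambda^{-\infty})$ for such quantities, and $f\doteq g$ if $f-g$ is negligible. We quote two estimates.

\begin{lemma}[{\cite[Theorem 2]{BFM}}]\label{lem:BFM}
On a compact flat surface with cone points, the spectral projector of $\sqrt{-\Delta}$ to $[k,k+1]$ has $L^2\to L^p$ norm $O((1+k)^{\delta(p)})$. In particular $|u|\lesssim\lambda^{1/2}$.
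\end{lemma}

\begin{lemma}[\cite{BD}]\label{lem:BD}
Let $\lambda^{-1}\leq a\leq1$. Suppose that $\widehat{F_j}$ is supported where $||\xi|-\lambda|\lesssim\lambda a^2$ and $\xi/|\xi|\in I_j$, for boundedly overlapping arcs $I_j$ of length $\sim a$. Then
\[
\Big\|\sum_jF_j\Big\|_{L^6(\R^2)}\lesssim h\Big(\sum_j\|F_j\|_{L^6(\R^2)}^2\Big)^{1/2}.
\]
\end{lemma}

\subsection{Periodic directions}
Let $S$ be the set of cone points of $X$ (one marked point if $X$ is a torus), and let $\rho$ be the distance to $S$. A \emph{saddle connection} is a straight segment which meets $S$ exactly in its endpoints. Its direction $\theta\in\mathbb S^1$ is called \emph{periodic}, and $L=L(\theta)\gtrsim1$ denotes the length of the shortest saddle connection in that direction. When $\theta$ is fixed we rotate so that $\theta=(1,0)$. Then $x$ is the horizontal coordinate, and $\Gamma$ is the graph formed by the horizontal saddle connections.

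\begin{lemma}\label{lem:geo}
The following hold uniformly in the periodic direction.
\begin{enumerate}
\item[(i)] $X\setminus\Gamma$ is a union of $O(1)$ flat cylinders with circumferences $\sim L$ and heights $\sim1/L$. After its lengths are divided by $L$, the graph $\Gamma$, with the cyclic order of the edges at each vertex, belongs to a fixed finite list.
\item[(ii)] For $Q\geq1$ and $\omega\in\mathbb S^1$ there is a periodic $\theta$ with $L\lesssim Q$ and $|\omega-\theta|\lesssim(LQ)^{-1}$.
\item[(iii)] There is $c>0$ with the following property. If $z\notin S$, $|\zeta_1|\leq cL$ and $|\zeta_2|\leq c/L$, then one of the two segments $z\pm[0,1]\zeta$ lies in $\{\rho\geq\min(\rho(z),c/L)\}$.
\end{enumerate}
\end{lemma}

We cut each cylinder along its middle circle into two \emph{collars}. Each collar is attached to one component of $\Gamma$.

\begin{lemma}\label{lem:rat}
Let $\Gamma_0$ be a component of $\Gamma$, and let $L_j$ be the circumferences of the collars attached to it. For every cycle $\gamma$ in $\Gamma_0$, the number $\int_\gamma dx$ is a rational linear combination of the $L_j$.
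\end{lemma}

These two lemmas are proved in the appendix. They are the only places where the lattice property is used.

\subsection{Angular multipliers}
A convex symmetric set $R\subset\R^2$ is \emph{free at $z$} if the straight segments $z+[0,1]\zeta$, $\zeta\in R$, avoid $S$. Then $\zeta\mapsto u(z+\zeta)$ solves $(\Delta+\lambda^2)u=0$ in $R$. If $R$ is not free at $z$, then $z$ is reached from $S$ by a vector of $R$. Hence
\begin{equation}\label{eq:bad}
|\{z\in X: R\text{ is not free at }z\}|\lesssim|R|.
\end{equation}
For fixed $\zeta$, the map $z\mapsto z+\zeta$ is injective and preserves area where it is defined.

A multiplier $m$ supported in $|\xi|\lesssim\lambda$ has \emph{type} $(\beta_1,\beta_2)$ in given orthonormal coordinates, where $\lambda^{-1}\leq\beta_i\leq\lambda$, if
\[
|\partial_1^j\partial_2^km|\lesssim_{j,k}\lambda^{C}\beta_1^{-j}\beta_2^{-k}
\]
with $C$ independent of $j,k$. Its kernel $\check m$ has negligible integral outside any rectangle $R$ with half-sides $\gtrsim h/\beta_1$ and $\gtrsim h/\beta_2$. If such an $R$ is free at $z$, we put $m(D)u(z)=\int_R\check m(\zeta)u(z-\zeta)\,d\zeta$. Up to negligible errors, this does not depend on how the kernel is truncated, and composition corresponds to the product of multipliers when the sum of the two rectangles is free.

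\begin{lemma}\label{lem:div}
Let $m$ have type $(\beta_1,\beta_2)$ and be supported where $\xi_1\sim\lambda$ and $|\xi_2|\leq\min(C\phi,\frac12)\lambda$. Assume that $\phi\beta_2\lesssim\beta_1$ and $\beta_2\lesssim\lambda\phi$. If $m$ vanishes on $|\xi|=\lambda$, then $m(D)u(z)\doteq0$ wherever it is defined.
\end{lemma}

\begin{proof}
The function $g(\xi_2)=(\lambda^2-\xi_2^2)^{1/2}$ satisfies $\beta_2^k|g^{(k)}|\lesssim\beta_1$ for $k\geq1$. Thus the type is unchanged in the variables $(\xi_1-g(\xi_2),\xi_2)$. By Taylor's formula, $m=(\lambda^2-|\xi|^2)m_1$ with $m_1$ of the same type. Then $\check m=(\Delta+\lambda^2)\check m_1$. We truncate $\check m_1$ smoothly and integrate by parts.
\end{proof}

When $\beta_1=\beta_2$ we may always take $\phi=1$.

A \emph{symbol of size $a$} is a function $\sigma$ on $\mathbb S^1$ which is supported in an arc of length $O(a)$ and satisfies $|\sigma^{(k)}|\lesssim_ka^{-k}$. All sizes will lie between $\lambda^{-3/4}$ and $\lambda^{-1/3}$. Fix an even $\chi\in C_c^\infty(-1,1)$ which equals $1$ on $[-\frac12,\frac12]$, and put
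\[
m_\sigma(\xi)=\sigma\Big(\frac\xi{|\xi|}\Big)\chi\Big(\frac{|\xi|-\lambda}{\lambda a}\Big),\qquad r_a=\frac h{\lambda a},\qquad k_\sigma=\chi(|\cdot|/r_a)\,\check m_\sigma,\qquad u_\sigma=k_\sigma*u.
\]
Then $\|k_\sigma\|_{L^1}\lesssim1$, and $(\Delta+\lambda^2)u_\sigma=0$ holds exactly on $\{\rho>r_a\}$. We write
\[
X_a=\{\rho\geq4r_a\},\qquad M(\sigma)=\sup_{X_a}|u_\sigma|,\qquad E(\sigma)=\int_{X_a}|u_\sigma|^2.
\]
By Lemma \ref{lem:div}, the choice of radial cutoff does not matter. So wherever $\rho$ exceeds twice all the radii involved, $u_\sigma$ is linear in $\sigma$ up to negligible errors, and
\begin{equation}\label{eq:calc}
u_{\sigma\tau}\doteq k_\tau*u_\sigma,\qquad\qquad u\doteq\sum_ju_{\sigma_j}\quad\text{if }\sum_j\sigma_j=1.
\end{equation}
For the second formula we use a common radial cutoff, together with the mean value property $k*u=\hat k(\lambda)u$ for radial $k$. All our sums have $O(\lambda^C)$ terms.

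If symbols $\sigma_j$ have comparable sizes and their supports overlap at most $n$ times, then
\begin{equation}\label{eq:bessel}
\sum_jE(\sigma_j)\lesssim n.
\end{equation}
This follows from Plancherel's theorem on discs of radius $\sim r_a$, summed over a boundedly overlapping cover.

\begin{lemma}\label{lem:move}
Let $\sigma$ have size $a$ and be supported within $O(a)$ of $e\in\mathbb S^1$. If $|s|\lesssim(\lambda a^2)^{-1}$ and the segment from $z$ to $z+se$ lies in $X_a$, then
\[
|u_\sigma(z)|\lesssim\sup_{|\zeta|\leq r_a}|u_\sigma(z+se+\zeta)|+O(\lambda^{-\infty}).
\]
In particular,
\begin{equation}\label{eq:out}
M(\sigma)\lesssim\sup_{X_a\cap\{\rho\geq\eta\}}|u_\sigma|+O(\lambda^{-\infty}).
\end{equation}
\end{lemma}

\begin{proof}
For $t$ between $0$ and $s$, the function $\sigma_t(\omega)=\sigma(\omega)e^{it\lambda(1-\omega\cdot e)}$ is the product of $\sigma$ and a symbol of size $a$. The derivative of $e^{-it\lambda}u_{\sigma_t}(z+te)$ is given by a multiplier which contains the factor $|\xi|-\lambda$, so it is negligible. Now apply \eqref{eq:calc} to $\sigma_s$. If $\rho(z)<\eta$, we take $s=\pm4\eta$, with the sign for which the distance to the nearby cone point increases. This is allowed since $a\leq\lambda^{-1/3}$, and it gives \eqref{eq:out}.
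\end{proof}

\subsection{Separation of variables}
Let $(\R/\ell\Z)_x\times(0,W)_y$ be a cylinder in a periodic direction $\theta$. Let $\sigma$ have size $a$ with $r_a\ll W$, and let $I=[4r_a,W-4r_a]$. For $y\in I$ we have
\begin{equation}\label{eq:modes}
u_\sigma=\sum_{\mu\in(2\pi/\ell)\Z}v_\mu(y)e^{i\mu x},\qquad v_\mu''=(\mu^2-\lambda^2)v_\mu.
\end{equation}
Let $n_\mu^2$ be the mean of $|v_\mu|^2$ over $I$. Since $\ell W\sim1$, we have $\sum n_\mu^2\lesssim E(\sigma)$.

\begin{lemma}\label{lem:modes}
Suppose that $\sigma$ is supported within $O(a)$ of a direction making an angle $\phi\leq\frac1{10}$ with $\theta$. Then the modes outside an interval
\[
|\mu-\lambda\cos\phi|\lesssim\lambda a(\phi+a)
\]
contribute negligibly to $u_\sigma$ and $\partial_yu_\sigma$ for $y\in I$.
\end{lemma}

\begin{proof}
Take a cutoff $\psi(\xi_1)$ adapted to this interval and equal to $1$ for $\xi\in\lambda\supp\sigma$. The multiplier $(1-\psi(\xi_1))m_\sigma(\xi)$ has type $(\lambda a(\phi+a),\lambda a)$ and vanishes on the circle. Horizontal rectangles of half-height $2r_a$ and any length are free at the points in question. So Lemma \ref{lem:div} gives $u_\sigma\doteq\psi(D_x)u_\sigma$, and likewise for $\partial_yu_\sigma$.
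\end{proof}

We call a mode \emph{open} if $\mu^2-\lambda^2\leq W^{-2}$. Solving the equation in \eqref{eq:modes} then gives
\begin{equation}\label{eq:open}
|v_\mu|\lesssim n_\mu,\qquad |v_\mu'|\lesssim(|\mu^2-\lambda^2|^{1/2}+W^{-1})n_\mu\qquad\text{on }I.
\end{equation}
Otherwise the mode is \emph{closed}, and we put $\kappa_\mu=(\mu^2-\lambda^2)^{1/2}$. A closed mode is a sum of two exponentials which decay from the two ends of $I$, each with initial size $O((\kappa_\mu W)^{1/2}n_\mu)$. Therefore
\begin{equation}\label{eq:closed}
v_\mu=c_\mu e^{-\kappa_\mu y}+g_\mu,\qquad |g_\mu|+\kappa_\mu^{-1}|g_\mu'|\lesssim n_\mu\qquad\text{for }4r_a\leq y\leq W/2.
\end{equation}

\section{The proof of the Main Theorem}\label{sec:main}

For a periodic direction of length $L$, the \emph{Fresnel angle} is
\[
\phi_L=(\lambda L)^{-1/2}.
\]
In the next two propositions $\theta$ is periodic with $L\lesssim Q:=\lambda^{1/3}/h$. The first concerns geometric waves.

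\begin{proposition}\label{prop:G}
Let $\sigma$ have size $a\geq h\lambda^{-2/3}$ and be supported within $O(a)$ of a direction which makes an angle $\phi$ with $\theta$. If $ha\lesssim\phi\leq\frac1{10}$ and $\lambda La\phi\gtrsim h^2$, then
\[
M(\sigma)^2\lesssim\lambda La\phi\,E(\sigma)+O(\lambda^{-\infty}).
\]
\end{proposition}

The second concerns diffracted waves.

\begin{proposition}\label{prop:D}
Let $P$ be a symbol of size $b=h^{50}\phi_L$ which equals $1$ within $b$ of $\theta$ and is supported within $2b$ of $\theta$. There are symbols $P_i$ of size $h^2\phi_L$, with boundedly overlapping supports contained in $\supp P$, such that
\[
M(P)^2\lesssim h^C\Big(E(P)+\sum_iE(P_i)+\lambda^{-10}\Big).
\]
\end{proposition}

We assume them for the rest of this section.

\subsection{The cells}
Define
\[
d(\omega)=\frac1{10}\max_{\theta}\frac{h^4\phi_L^2}{h^2\phi_L+|\omega-\theta|},\qquad\omega\in\mathbb S^1,
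\]
where $\theta$ runs over the finitely many periodic directions with $L\lesssim Q$. This function is $\frac1{10}$-Lipschitz, and Lemma \ref{lem:geo}(ii) gives the lower bound in
\begin{equation}\label{eq:d}
h^2\lambda^{-2/3}\lesssim d(\omega)\lesssim h^2\lambda^{-1/2}.
\end{equation}
Take a Whitney partition of unity $\{\sigma_J\}$, where $\sigma_J$ has size $a_J=d(\omega_J)$ and is supported in the \emph{cell} $J=\{|\omega-\omega_J|\leq a_J\}$. The doubled cells overlap boundedly, and $r_{a_J}\lesssim\eta/h$. We claim that
\begin{equation}\label{eq:cells}
\sum_JM(\sigma_J)^2\lesssim h^C.
\end{equation}

Assign to each $J$ a direction $\theta$ which attains the maximum at $\omega_J$, and let $\phi=|\omega_J-\theta|$. If $\phi\geq h^3\phi_L$, then $\lambda La_J\phi\sim h^4$ and $ha_J\lesssim\phi$. Also $\phi\lesssim h^2\lambda^{-1/3}$ by \eqref{eq:d}. So Proposition \ref{prop:G} applies. By \eqref{eq:bessel}, used for each dyadic size, these cells contribute $O(h^4\log\lambda)$.

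If $\phi<h^3\phi_L$, then $h\phi_L\lesssim a_J\lesssim h^2\phi_L$. We have $\sigma_J=\sigma_JP$ with $P$ as in Proposition \ref{prop:D}, so $M(\sigma_J)\lesssim M(P)+O(\lambda^{-\infty})$. For $L$ in a dyadic range, an arc of length $O(b)$ contains $O(h^{49})$ such cells. Hence the supports of the symbols $P$, counted once for each cell, overlap $O(h^{49})$ times, and so do those of the $P_i$. Proposition \ref{prop:D} and \eqref{eq:bessel} complete the proof of \eqref{eq:cells}.

\subsection{Small balls and the cone points}
Let $\rho(z)\geq10h\eta$. Let $\tilde u$ equal $u(z+\cdot)$ on $|\zeta|\leq2h\eta$ and vanish elsewhere, and put $F_J=m_{\sigma_J}(D)\tilde u$. On $|\zeta|\leq h\eta$ we have $F_J\doteq u_{\sigma_J}(z+\cdot)$ and $\sum F_J\doteq\tilde u$. Take a Schwartz function $\psi$ with $|\psi|\geq1$ on the unit disc and with compact Fourier support. Since $\eta^{-1}\ll\lambda a_J$, the Fourier supports of the functions $\psi(\cdot/\eta)F_J$ overlap boundedly. Thus \eqref{eq:cells} gives
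\begin{equation}\label{eq:ball1}
\int_{B(z,\eta)}|u|^2\lesssim h^C\eta^2.
\end{equation}

Near $S$ we use Rellich's identity for the field $\rho\partial_\rho$. The cone points contribute nothing because $u\in H^1$, and we obtain
\[
2\lambda^2\int_{\rho\leq t}|u|^2\leq t\int_{\rho=t}\big(|\nabla u|^2+\lambda^2|u|^2\big).
\]
Average over $20h\eta\leq t\leq30h\eta$, and apply Caccioppoli's inequality and \eqref{eq:ball1} in $\{10h\eta\leq\rho\leq40h\eta\}$. This shows that \eqref{eq:ball1} holds for all $z$. A covering argument gives \eqref{eq:ball}.

Next let $g$ be the product of $u$ and a cutoff which equals $1$ for $\rho\leq20h\eta$ and vanishes for $\rho\geq30h\eta$. The same estimates give
\[
\|g\|_{L^2}+\frac\eta\lambda\|(\Delta+\lambda^2)g\|_{L^2}\lesssim h^C\eta.
\]
We split $g$ into unit spectral clusters. By Lemma \ref{lem:BFM} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:tip}
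\|u\|_{L^6(\rho\leq20h\eta)}\lesssim h^C\eta\Big(\sum_{k\geq0}\frac{(1+k)^{1/3}}{1+\eta^2\lambda^{-2}(k^2-\lambda^2)^2}\Big)^{1/2}\lesssim h^C\lambda^{1/6}\eta^{1/2}=h^C.
\end{equation}

\subsection{Decoupling between the cone points}
Put $K=\lambda^\epsilon$ and $a_\nu=\lambda^{-1/3}K^{-\nu}$. For each $\nu\geq0$ take a boundedly overlapping partition of unity into symbols $\tau$ of size $a_\nu$, supported in arcs of length at most $2a_\nu$. Let $\mathcal A_\nu$ consist of those $\tau$ for which $d\leq2Ka_\nu$ on $\supp\tau$, and set
\[
N_\nu^2=\sum_{\tau\in\mathcal A_\nu}\|u_\tau\|_{L^6(X_{a_\nu})}^2.
\]
By \eqref{eq:d}, $\mathcal A_0$ is the whole partition, and $\mathcal A_\nu$ is empty once $Ka_\nu\leq\lambda^{-2/3}$. Call $\tau\in\mathcal A_\nu$ \emph{terminal} if $d\geq a_\nu$ somewhere on its support. If $\tau$ is not terminal, then $a_\nu\geq\lambda^{-2/3}$, and the symbols $\tau'$ of the next partition whose supports meet $\supp\tau$ belong to $\mathcal A_{\nu+1}$. We call them the children of $\tau$. Each $\tau'$ is a child of $O(1)$ symbols.

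By \eqref{eq:calc} and \eqref{eq:out},
\[
M(\tau)\lesssim\sum_{J\cap\supp\tau\neq\emptyset}M(\sigma_J)+O(\lambda^{-\infty}).
\]
The sum has $O(1)$ terms if $\tau$ is terminal, and $O(a_\nu\lambda^{2/3})$ terms otherwise. Each cell occurs for $O(K)$ symbols in $\mathcal A_\nu$. Hence \eqref{eq:cells} implies
\begin{equation}\label{eq:sup}
\sum_{\tau\text{ terminal}}M(\tau)^2\lesssim Kh^C,\qquad\sum_{\tau\text{ not terminal}}M(\tau)^2\lesssim Kh^Ca_\nu\lambda^{2/3}.
\end{equation}

Fix a symbol $\tau\in\mathcal A_\nu$ which is not terminal. Write $a=a_\nu$ and $a'=a/K$, and choose the first coordinate axis in $\supp\tau$. Put
\[
\beta_1=\lambda a'^2,\qquad\beta_2=\lambda a'^2/a,\qquad R=\{|\zeta_1|\leq1/\beta_1,\ |\zeta_2|\leq1/\beta_2\}.
\]
Let $G_n$ be the set of points at which $nhR$ is free. For $z\in G_4$ let $\tilde u=\mathbf 1_{4hR}\,u(z+\cdot)$. For each child $\tau'$ define $F_{\tau'}$ by applying to $\tilde u$ the multiplier
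\[
(\tau\tau')(\xi/|\xi|)\,\chi\big((|\xi|-\lambda)/\beta_1\big),
\]
which has type $(\beta_1,\beta_2)$. By Lemma \ref{lem:div} with $\phi=a$, on $hR$ we have
\[
F_{\tau'}\doteq(k_\tau*u_{\tau'})(z+\cdot),\qquad\sum_{\tau'}F_{\tau'}\doteq u_\tau(z+\cdot).
\]
Multiply by a Schwartz function adapted to $R$ whose Fourier support lies in the dual rectangle. This changes $|\xi|$ by $O(\beta_1+a\beta_2)=O(\lambda a'^2)$ and $\xi/|\xi|$ by $O(a')$. So Lemma \ref{lem:BD} gives
\[
\|u_\tau(z+\cdot)\|_{L^6(R)}\lesssim h\Big(\sum_{\tau'}\|u_{\tau'}(z+\cdot)\|_{L^6(2hR)}^2\Big)^{1/2}+O(\lambda^{-\infty}).
\]
We take the $L^6$ norm in $z\in G_4$ and use Minkowski's inequality. Since $G_5+R\subset G_4$ and $G_4+2hR\subset X_{a'}$, we get
\begin{equation}\label{eq:good}
\|u_\tau\|_{L^6(G_5)}\lesssim h^2\Big(\sum_{\tau'}\|u_{\tau'}\|_{L^6(X_{a'})}^2\Big)^{1/2}+O(\lambda^{-\infty}).
\end{equation}

On the rest of $X_a$ we use only the size of $u_\tau$. By \eqref{eq:bad} we have $|X\setminus G_5|\lesssim h^2K^4\lambda^{-2}a^{-3}$, and so
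\begin{equation}\label{eq:badL6}
\|u_\tau\|_{L^6(X_a\setminus G_5)}^2\lesssim hK^2(a\lambda^{2/3})^{-1}M(\tau)^2.
\end{equation}
The factor $(a\lambda^{2/3})^{-1}$ cancels the loss in \eqref{eq:sup}. Together, \eqref{eq:sup}, \eqref{eq:good} and \eqref{eq:badL6} yield
\[
N_\nu\lesssim h^2N_{\nu+1}+K^2h^C.
\]
There are at most $1/\epsilon$ steps, so $N_0\lesssim\lambda^{4\epsilon}h^C$.

Finally, repeat the proof of \eqref{eq:good} with $u$ in place of $u_\tau$, with $a'=a_0$ and with $\beta_1=\beta_2=\lambda a_0^2=1/\eta$. It gives $\|u\|_{L^6(\rho\geq10h\eta)}\lesssim h^2N_0+1$. In view of \eqref{eq:tip}, and since $\epsilon$ is arbitrarily small, this proves \eqref{eq:main}. Theorem \ref{thm:main} is thus reduced to the two propositions.

\section{The proof of Proposition \ref{prop:G}}\label{sec:G}

Write $r=r_a$, so that $r\leq\eta\ll1/L$. First let $z$ be at distance at least $4r$ from $\Gamma$. By Lemma \ref{lem:modes}, only $O(\lambda La\phi)$ modes in \eqref{eq:modes} matter. Since $a\ll\phi$, they satisfy $0<\mu<\lambda$, so they are open. By \eqref{eq:open} and the Cauchy--Schwarz inequality,
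\begin{equation}\label{eq:inside}
|u_\sigma(z)|^2\lesssim\lambda La\phi\,E(\sigma)+O(\lambda^{-\infty}).
\end{equation}

Now let $z\in X_a$ be within $4r$ of $\Gamma$. Let $e$ be the direction in the statement, and put $s=10r/\sin\phi$. The hypotheses give
\[
s\sim\frac h{\lambda a\phi}\lesssim\min\Big\{\frac Lh,\ \frac1{\lambda a^2}\Big\}.
\]
The vertical component of $se$ has length $10r\ll1/L$. By Lemma \ref{lem:geo}(iii), one of the segments $z\pm[0,s]e$ stays in $X_a$. Its endpoint is at distance at least $6r$ from $\Gamma$, so \eqref{eq:inside} holds on the disc of radius $r$ about that endpoint. Lemma \ref{lem:move} then gives \eqref{eq:inside} at $z$. \qed

\section{The proof of Proposition \ref{prop:D}}\label{sec:D}

Let $w=(L/\lambda)^{1/2}=(\lambda\phi_L)^{-1}$ be the width of the Fresnel zone. We have $w\ll1/L$. In each collar, $y$ denotes the distance to $\Gamma$. Put
\[
v=u_P,\qquad B=M(P),\qquad y_0=8r_b=8h^{-49}w,
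\]
so that $X_b=\{\rho\geq y_0/2\}$.

Write $P=P_0+\sum_iP_i$. Here $P_0$ has size $h^3\phi_L$ and is supported within $2h^3\phi_L$ of $\theta$. The $P_i$ are $O(h^{48})$ symbols of size $h^2\phi_L$, at angles $\gtrsim h^3\phi_L$ from $\theta$. Set
\[
m=E(P)^{1/2}+\sum_iM(P_i)+\lambda^{-5}.
\]
Proposition \ref{prop:G} applies to each $P_i$, so it suffices to prove that $B\leq h^{100}m$ for large $\lambda$. We suppose that
\begin{equation}\label{eq:contra}
m<h^{-100}B
\end{equation}
and derive a contradiction. All terms $o(\cdot)$ below are uniform in $\theta$ and $u$.

\medskip
{\bf Step 1: derivative bounds.} We claim that
\begin{equation}\label{eq:bern}
|\partial_yv|\lesssim h^3B/w,\qquad|(\partial_x-i\lambda)v|\lesssim h^6B/L\qquad\text{on }X_b.
\end{equation}
By Lemma \ref{lem:div}, these two derivatives are, up to sign and negligible errors, $i\lambda u_{fP}$ with $f=\sin\phi$ and $f=\cos\phi-1$. Here $\phi$ is the angle measured from $\theta$, and $fP$ is a constant multiple of a symbol of size $b$. On $\{\rho\geq\eta\}$ we apply \eqref{eq:calc} to
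\[
fP=(fP_0)P+\sum_ifP_i.
\]
This gives the bounds $(h^3B+h^{50}m)/w$ and $(h^6B+h^{100}m)/L$. They extend to $X_b$ by \eqref{eq:out}. Now \eqref{eq:bern} follows from \eqref{eq:contra}.

\medskip
{\bf Step 2: the energy identity.} Let $\|\cdot\|$ be the root mean square over a horizontal circle. By Lemma \ref{lem:modes}, only modes with $|\mu^2-\lambda^2|^{1/2}\lesssim\lambda b$ matter. By \eqref{eq:open} and \eqref{eq:closed}, in each collar and for $y\geq y_0$ we have
\begin{equation}\label{eq:exp}
v=\sum_{\mu}A_\mu e^{i\mu x-\kappa_\mu(y-y_0)}+g,\qquad\|g\|\lesssim m,\quad\|\partial_yg\|\lesssim\lambda bm.
\end{equation}
The sum runs over the closed modes in this range, and $\sum|A_\mu|^2\lesssim B^2$.

Apply Green's formula to $v$ on $\{y\leq y_0,\ \rho\geq y_0/2\}$, which has area $O(Ly_0)$. The circles $\rho=y_0/2$ contribute $O(\lambda y_0B^2)$. Moreover
\[
|\nabla v|^2-\lambda^2|v|^2\geq-2\lambda|v|\,|(\partial_x-i\lambda)v|.
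\]
Thus \eqref{eq:bern} gives
\[
-\operatorname{Re}\int_{y=y_0}\bar v\,\partial_yv\,dx\leq Ch^6\lambda y_0B^2,
\]
where the integral is taken over all collars. We insert \eqref{eq:exp}; the terms containing $g$ are $O(L\lambda bmB)$. Multiplying by $w/L=1/(\lambda w)$, we find that in each collar
\begin{equation}\label{eq:energy}
\sum_\mu\kappa_\mu w|A_\mu|^2\lesssim h^6\frac{y_0}wB^2+h^{50}mB\lesssim h^{-43}B^2.
\end{equation}

Call a mode in \eqref{eq:exp} \emph{slow} if $\kappa_\mu w\leq h^{-10}$. Consecutive values of $\kappa_\mu^2$ differ by $\gtrsim\lambda/L=w^{-2}$, so the $j$th collar has at most one slow mode. Denote its data by $\mu_j,\kappa_j,A_j$, and put $Z_j(x)=A_je^{i\mu_jx}$. If there is no slow mode, put $A_j=0$ and $Z_j=0$. By \eqref{eq:exp} and \eqref{eq:energy},
\begin{equation}\label{eq:slow}
\big\|v-Z_je^{-\kappa_j(y-y_0)}\big\|\lesssim h^{-16}B,\qquad y\geq y_0.
\end{equation}
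For a slow mode we also have
\begin{equation}\label{eq:mu}
|\mu_j-\lambda|L\lesssim(\kappa_jw)^2\leq h^{-20}.
\end{equation}

Take a point of $X_b$ where $|v|=B$. If $y<y_0$ there, move vertically to $y=y_0$; by \eqref{eq:bern} this changes $v$ by $O(h^{-46}B)$. By \eqref{eq:bern} again, $|v|\gtrsim B$ on a horizontal interval of length $\gtrsim h^{-6}L$ through the resulting point. So \eqref{eq:slow} shows that
\begin{equation}\label{eq:A}
A:=\max_j|A_j|\gtrsim h^{-3}B.
\end{equation}
Let $\Gamma_0$ be a component of $\Gamma$ with a collar in which this maximum is attained. From now on $j$ runs over the collars attached to $\Gamma_0$, and $L_j$ are their circumferences.

\medskip
{\bf Step 3: the layer is resonant.} Regard $Z_j$ as a function on the boundary circle of its collar. Let an edge of $\Gamma_0$ lie between the collars $j$ and $j'$. Over the middle half of the edge, the values of $v$ at height $y_0$ on the two sides differ by $O(h^{-46}B)$. By \eqref{eq:slow} and \eqref{eq:A}, we have $Z_j-Z_{j'}=o(A)$ at some point of the edge. By \eqref{eq:mu}, it follows that
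\begin{equation}\label{eq:match}
Z_j-Z_{j'}=o(A)\quad\text{along the whole edge}.
\end{equation}

Consecutive sectors at a vertex share an edge, and $\Gamma_0$ is connected. Hence $|A_j|=(1+o(1))A$ for all $j$, and in particular each of these collars has a slow mode. Moreover, the values of the $Z_j$ at a vertex agree up to $o(A)$. Along an edge of length $\ell$, traversed in the direction $\theta$, this value is multiplied by $e^{i\lambda\ell}+o(1)$. Therefore
\begin{equation}\label{eq:per1}
\operatorname{dist}\Big(\lambda\int_\gamma dx,\ 2\pi\Z\Big)=o(1)
\end{equation}
for $\gamma$ in a basis of $H_1(\Gamma_0;\Z)$, fixed for each graph of the finite list.

We now improve this error. Let $\kappa=\max_j\kappa_j$. By Lemmas \ref{lem:rat} and \ref{lem:geo}(i), there are bounded integers $n\geq1$ and $n_j$ with $n\int_\gamma dx=\sum n_jL_j$. Since $\mu_jL_j\in2\pi\Z$, \eqref{eq:mu} shows that $\lambda\int_\gamma dx$ is within $O((\kappa w)^2)$ of $(2\pi/n)\Z$. Together with \eqref{eq:per1}, this gives
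\begin{equation}\label{eq:per2}
\operatorname{dist}\Big(\lambda\int_\gamma dx,\ 2\pi\Z\Big)\lesssim(\kappa w)^2.
\end{equation}

\medskip
{\bf Step 4: a resonant layer cannot decay.} Let $\Sigma$ be the neighborhood $\{y<2w\}$ of $\Gamma_0$. In the coordinates $(x/L,y/w)$ it is one of finitely many surfaces. On each of them choose closed real one-forms which represent a basis of the first cohomology, vanish near the vertices, and are constant multiples of $dx$ in each collar for $y\geq w$. By \eqref{eq:per2}, there is a combination $\beta$ of these forms, with coefficients $O((\kappa w)^2)$, such that $\lambda\,dx+\beta$ has periods in $2\pi\Z$. Then
\[
V=\exp\Big(i\int(\lambda\,dx+\beta)\Big)
\]
is a single-valued unimodular function on $\Sigma$. Near each vertex it is a constant multiple of $e^{i\lambda x}$. For $y\geq w$ it equals $c_je^{i\mu_jx}$ with $|c_j|=1$, since $\mu_j$ is the point of $(2\pi/L_j)\Z$ nearest to $\lambda$. Using $\lambda/L=w^{-2}$, we find
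\begin{equation}\label{eq:V}
|(\Delta+\lambda^2)V|\lesssim\kappa^2.
\end{equation}
Since $V$ varies by $o(1)$ on vertical segments, \eqref{eq:match} shows that the numbers $\bar c_jA_j$ agree up to $o(A)$.

Let $V_1=\chi(y/2w)V$ and $f=(\Delta+\lambda^2)V_1$. The function $V_1$ is Lipschitz and its Laplacian is bounded, so it lies in the domain of the Friedrichs Laplacian. Hence $\int u\bar f=0$. The function $f$ is supported in $\{\rho\gtrsim w\}$. Locally it is $e^{i\lambda x}$ times a function which is smooth at the scale $w\gg r_b$. Since $m_P=1$ on a disc of radius $\sim\lambda b$ about $(\lambda,0)$, the adjoint of convolution with $k_P$ reproduces $f$ up to a negligible error. Thus
\[
\int v\bar f\doteq0.
\]

By \eqref{eq:V}, the region $y\leq w$ contributes $O(Lw\kappa^2B)$ to this integral. By Green's formula and \eqref{eq:closed}, the region $y\geq w$ contributes
\[
\int_{y=w}\bar V\,\partial_yv\,dx=-\sum_jL_j\kappa_j\Big(\bar c_jA_je^{-\kappa_j(w-y_0)}+O(m)\Big).
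\]
The brackets agree up to $o(A)$ and have modulus $(1+o(1))A$, so the sum has modulus $\gtrsim L\kappa A$. Since $\kappa\gtrsim L\gtrsim1$ and $B\geq\lambda^{-5}$, the negligible errors can be dropped. We conclude that
\[
A\lesssim\kappa wB\leq h^{-10}B,
\]
which contradicts \eqref{eq:A}. \qed

\section{Appendix: The proofs of the geometric lemmas}

\begin{proof}[{\bf The proof of Lemma \ref{lem:geo}}]
(i) By Veech \cite{V1}, a lattice surface decomposes into cylinders in each saddle connection direction. These directions form finitely many orbits under the affine group, corresponding to the cusps. An affine automorphism multiplies all lengths in a given direction by one factor, and the heights of the cylinders by its inverse. This gives (i).

(ii) Contract the direction $\omega$ by $Q$ and expand the orthogonal direction by $Q$. The new surface has the same area. By growing a disc about a point of $S$, we find on it a saddle connection of length $O(1)$. On $X$ this saddle connection has components $O(Q)$ along $\omega$ and $O(1/Q)$ across $\omega$. Its length is $\sim L$ by (i), and (ii) follows.

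(iii) By (i) there is $c_0>0$ such that, with $R=\{|\zeta_1|\leq c_0L,\ |\zeta_2|\leq c_0/L\}$, the part lying over $R$ of the tangent cone at any point of $S$ is immersed in $X$ and meets $S$ only at its tip. Let $\zeta\in\frac14R$. If $\frac12R$ is free at $z$, then $\rho\gtrsim1/L$ on both segments. Otherwise $z$ lies over $\frac12R$ in one of these cones, and we choose the sign for which the distance to the tip increases. The segment stays over $\frac34R$, which proves (iii).
\end{proof}

\begin{proof}[{\bf The proof of Lemma \ref{lem:rat}}]
Let $\hol=(\hol_1,\hol_2):H_1(X;\Q)\to\R^2$ be the horizontal and vertical periods. Let $\mathcal V\subset H^1(X;\R)$ be the real span of the classes $f\circ\hol$, where $f:\R^2\to\Q$ is $\Q$-linear. We use two known facts about lattice surfaces.
\begin{itemize}
\item The image of $\hol$ is a two-dimensional vector space over the trace field $k\subset\R$ of the affine group \cite{GJ,KS}. Thus $\dim\mathcal V=2n$, where $n=[k:\Q]$.
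\item The space $\mathcal V$, which is the sum of the Galois conjugates of the plane spanned by $\hol_1$ and $\hol_2$, is a Hodge substructure on every surface in the $GL_2^+(\R)$ orbit of $X$ \cite[Section 2]{Mo}. That is, when classes are represented by harmonic forms, $\mathcal V$ is invariant under the Hodge star.
\end{itemize}

Let $\mathcal W\subset\mathcal V$ be the span of the classes $f\circ\hol_2$, where $f:\R\to\Q$ is $\Q$-linear. The horizontal vectors in the image of $\hol$ form a line over $k$, so $\dim\mathcal W=n$. The vertical period of a cycle is the sum of its intersection numbers with the core circles of the cylinders, weighted by their heights. Hence each class in $\mathcal W$ is a combination of the Poincar\'e duals of these disjoint circles, and the cup product vanishes on $\mathcal W$. It follows that $\mathcal V=\mathcal W\oplus*\mathcal W$, orthogonally, on every surface of the orbit.

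Let $f:\R\to\Q$ be $\Q$-linear with $f(L_j)=0$ for all collars attached to $\Gamma_0$. It suffices to show that $\alpha=f\circ\hol_1\in\mathcal V$ vanishes on the cycles of $\Gamma_0$.

Let $X^t$ be $X$ with all heights multiplied by $t\geq1$. On $X^t$ write $\alpha=\beta_t'+*\beta_t$ with harmonic $\beta_t,\beta_t'\in\mathcal W$. Comparison with a fixed smooth representative of $\alpha$ which vanishes near $S$ gives $\|\beta_t\|_{L^2}\lesssim t^{1/2}$. Let $\Sigma_t$ be the union of $\Gamma_0$ and its collars in $X^t$. Classes in $\mathcal W$ vanish on $\Sigma_t$. So there $\beta_t=dG_t$ for a harmonic function $G_t$, and $*dG_t$ has the same periods as $\alpha$.

In each cylinder adjacent to $\Gamma_0$, both $\beta_t$ and $*\beta_t$ have zero period along the core circle. Thus the Fourier series of $\beta_t$ has no constant mode, and $\beta_t=O(e^{-ct})$ on the middle circle. These circles form the boundary of $\Sigma_t$, and the flux of $G_t$ through each of them is zero. In Green's formula we may therefore subtract from $G_t$ its mean on each circle, and we obtain
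\[
\int_{\Sigma_t}|dG_t|^2=O(e^{-ct}).
\]
All the $\Sigma_t$ contain an isometric copy of one fixed neighborhood of $\Gamma_0$. By interior estimates for harmonic functions, the periods of $*dG_t$ on the cycles of $\Gamma_0$ tend to zero as $t\to\infty$. They equal the periods of $\alpha$, which therefore vanish.
\end{proof}

\end{document}
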